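\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\SD}{\mathsf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\DHam}{\mathfrak{DHam}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\rhom}{R\mathcal Hom}
\DeclareMathOperator{\rsect}{R\Gamma}
\DeclareMathOperator*{\colim}{colim}

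\title{Singular supports are exactly the stably $\gamma$-rigid sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a closed connected manifold. The group $\DHam_c(T^*N)$ of compactly supported Hamiltonian maps carries the spectral norm $\gamma$, which goes back to \cite{Vi1}. Viterbo \cite{Vi2} used this norm to define coisotropy for arbitrary closed sets, as Usher \cite{U1,U2} had done with Hofer's norm. We need a version of the definition that keeps track of the support of the Hamiltonians.

\begin{defn}\label{def-rigid}
Let $U\subset T^*N$ be open and let $V$ be closed in $U$. We say that $V$ is {\bf $\gamma$-rigid in $U$ at $x$} if, for every neighbourhood $B$ of $x$, there is $\delta>0$ such that $\gamma(\varphi)>\delta$ whenever $\varphi\in\DHam_c(U)$ and $\varphi(V)\cap B=\emptyset$. We say that $V$ is {\bf stably $\gamma$-rigid in $U$ at $x$} if $V\times 0_{S^1}$ is $\gamma$-rigid in $U\times T^*S^1$ at $(x,o)$, where $o\in 0_{S^1}$. If $x$ is not mentioned, the condition is required at all points of $V$.
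\end{defn}

Thus $V$ is $\gamma$-coisotropic at $x$ when it is $\gamma$-rigid at $x$ in some ball centred at $x$. Guillermou and Viterbo strengthened the involutivity theorem of Kashiwara and Schapira \cite[Theorem 6.5.4]{KS} as follows.

\begin{thm}[{\cite[Theorem 1.2]{GV}}]\label{thm-GV}
For $\F\in\SD^b(N)$, the set $SS(\F)$ is $\gamma$-coisotropic.
\end{thm}

This theorem does not say which sets are singular supports, nor how large $\delta$ can be. After one stabilization, we answer the first question exactly and the second up to a factor $2$. We write $\SD(N)$ for the unbounded derived category of sheaves over a field $k$, $\T(N)$ for the Tamarkin category, and $RS$ for the reduced singular support (see Section~\ref{sec-not}).

\begin{thm}\label{thm-main}
Let $U\subset T^*N$ be open and let $V$ be closed in $U$.
\begin{enumerate}
\item $V$ is stably $\gamma$-rigid in $U$ at $x$ if and only if there is $\F\in\T(N)$ with $x\in RS(\F)\cap U\subset V$.
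\item $V$ is stably $\gamma$-rigid in $U$ if and only if $V=RS(\F)\cap U$ for some $\F\in\T(N)$.
\item If $U$ and $V$ are conic, this holds if and only if $V=SS(\F)\cap U$ for some $\F\in\SD(N)$.
\end{enumerate}
\end{thm}

In particular, \emph{a closed conic subset of $T^*N$ is the singular support of a sheaf if and only if it is stably $\gamma$-rigid in $T^*N$}. No regularity is assumed. Stable $\gamma$-rigidity implies $\gamma$-rigidity (Remark~\ref{rem-unstable}), so Theorem~\ref{thm-main} contains Theorem~\ref{thm-GV}.

We deduce Theorem~\ref{thm-main} from a comparison of two energies. A {\bf rectangle} is a set $D=I\times[-r,r]\subset T^*S^1$, where $r>0$ and $I\subsetneq S^1$ is a closed arc of length $|I|>0$. For $A\subset U$ compact, put
$$
e_U(V,A;D)=\inf\left\{\gamma(\Phi)\ \middle|\ \begin{array}{l}\Phi\in\DHam_c(U\times T^*S^1),\\ \Phi(V\times 0_{S^1})\cap(A\times D)=\emptyset\end{array}\right\}
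$$
and $e_U(V,A)=\sup_D e_U(V,A;D)$.

The second energy uses the Tamarkin morphism $\tau_a\colon\F\to T_a\F$. For $Z\subset T^*N$ closed and $B\subset T^*N$ open, let $s(Z,B)$ be the infimum of the $a>0$ with the following property: for every manifold $Y$ and every $\F\in\T(N\times Y)$ with $RS(\F)\subset Z\times T^*Y$, the morphism $\tau_a(\F)$ factors through some $\G$ with $RS(\G)\cap(B\times T^*Y)=\emptyset$. We put
$$
s_U(V,A)=\inf_{B\supset A}s\big(V\cup(T^*N\setminus U),B\big).
$$

\begin{thm}\label{thm-energy}
For all $U$, $V$, $A$ as above we have, in $[0,+\infty]$,
$$
s_U(V,A)\leq e_U(V,A)\leq 2\,s_U(V,A).
$$
\end{thm}

The main point is the upper bound, which produces Hamiltonian maps from the absence of sheaves. One would like to delete the word ``stably'' from Theorem~\ref{thm-main}. This is impossible, even for conic sets and $U=T^*N$.

\begin{thm}\label{thm-example}
Assume $\operatorname{char}k\neq2$ and let $N=\CC P^2\times S^1$. There is a closed conic set that is $\gamma$-rigid in $T^*N$ and is not the singular support of any object of $\SD(N)$.
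\end{thm}

For the local notion of Theorem~\ref{thm-GV} we obtain the following.

\begin{prop}\label{prop-local}
For $V\subset T^*N$ closed and $x\in V$, the following are equivalent:
\begin{enumerate}
\item there is $\F\in\T(N)$ such that $x\in RS(\F)$ and $RS(\F)\subset V$ near $x$;
\item $V\times 0_{S^1}$ is $\gamma$-coisotropic at $(x,o)$.
\end{enumerate}
If $V$ lies in a smooth hypersurface near $x$, they are also equivalent to
\begin{enumerate}
\item[(3)] $V$ is $\gamma$-coisotropic at $x$.
\end{enumerate}
\end{prop}

We do not know whether (3) implies (1) in general, nor whether the factor $2$ in Theorem~\ref{thm-energy} is needed.

\begin{rem}
The passage from sheaves to rigidity, including our lower bound, follows Tamarkin \cite{Ta}, Asano--Ike \cite{AI1} and \cite{GV}; see \cite{AIKL} for contact analogues. Chiu \cite{Ch} bounded disjunction energies from below by an energy, close to $s$, defined with microlocal projectors. Cant--Zhang \cite{CZ} bounded the stable displacement energy from below by a spectral capacity.

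In the opposite direction, the closest result we know is Asano's characterization of heavy sets by sheaves \cite{As}. It detects non-torsion sheaves supported in a compact set. Here torsion sheaves are allowed, and the set is recovered point by point. In \cite{AGHIV} the reduced singular support is identified with the $\gamma$-support for sheaves coming from the Humili\`ere completion, and a product with $0_{S^1}$ already appears in the proof. The use of commutators to study displacement goes back to Eliashberg--Polterovich \cite{EP}.
\end{rem}

\section{Notation and conventions}\label{sec-not}

\begin{itemize}
\item For a manifold $X$, we regard $\SD(X)$ as a stable $\infty$-category, so that cones, pushouts and colimits are functorial. All functors are derived. The estimates of \cite[\S5.4]{KS} hold in this setting, see \cite{RS} and \cite[\S3]{Zh}.

\item We write $(x,t;\xi,\tau)$ for points of $T^*(X\times\R)$ and put $\rho(x,t;\xi,\tau)=(x;\xi/\tau)$ on $\{\tau>0\}$. Convolution in $t$ is denoted by $*$, and translation by $c$ in $t$ by $T_c$. The category $\T(X)\subset\SD(X\times\R)$ is the image of the projector $\F\mapsto\F*k_{[0,+\infty[}$, which does not change $SS(\F)\cap\{\tau>0\}$ (see \cite{Ta,GS}). For $\F\in\T(X)$ we have $SS(\F)\subset\{\tau\geq0\}$, and $RS(\F)$ is the closure of $\rho(SS(\F)\cap\{\tau>0\})$. It is empty only if $\F=0$. For $\F\in\SD(X)$ we have $RS(\F\boxtimes k_{[0,+\infty[})=SS(\F)$ by \cite[\S7]{GV}.

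\item The fibre of $\tau_a(\F)$ is $\F*k_{[0,a[}$. We call $\F$ {\bf $a$-torsion} if $\tau_a(\F)=0$. An object that is $a$-torsion for all $a>0$ is zero \cite[Lemma 6.4]{GV}. Since $\colim_c k_{[c,+\infty[}=0$, we have
\begin{equation}\label{eq-colim}
\colim_{c\to+\infty}T_c\F=0\qquad\text{for }\F\in\T(X).
\end{equation}

\item Composition of kernels, with convolution in $t$, is denoted by $\circ$. Its unit is $\one=k_{\Delta\times[0,+\infty[}$. In each variable it commutes with colimits, with $T_c$ and with $\tau_c$ (see \cite[\S6.2]{GV}).
\end{itemize}

\section{Singular supports in families}

Let $\Omega\subset T^*X\setminus0_X$ be open and conic. Following \cite[Definition 3.1]{GV}, an {\bf $\Omega$-lens} is a relatively compact set $\Sigma=\{g_1<0\}\setminus\{g_0<0\}$. Here $(g_c)_{c\in[0,1]}$ is a $C^1$ family of functions near $\overline\Sigma$ such that $dg_c\in\Omega$, the sets $\{g_c<0\}$ increase with $c$, and the hypersurfaces $\{g_c=0\}$ agree outside $\overline\Sigma$. By \cite[Lemmas 3.2 and 3.3]{GV}, the following are equivalent:
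\begin{itemize}
\item $SS(\F)\cap\Omega=\emptyset$;
\item $\RHom(k_\Sigma,\F)=0$ for all $\Omega$-lenses $\Sigma$;
\item $\rsect(X;k_\Sigma\otimes\F)=0$ for all $(-\Omega)$-lenses $\Sigma$.
\end{itemize}
In particular the first condition is stable under colimits.

It is enough to test special lenses. Take $C^1$ coordinates $(x_1,x')$ centred at a point where $dx_1\in\Omega$. Take a smooth function $\kappa\geq0$ with $\kappa(0)>0$, with small support and small $C^1$ norm. The {\bf test sets} $\Sigma=\{0\leq x_1<\kappa(x')\}$ form a basis of neighbourhoods of $0$ in $\{x_1\geq0\}$. Hence $(\rsect_{\{x_1\geq0\}}\F)_0=\colim\RHom(k_\Sigma,\F)$, and $SS(\F)$ misses $\Omega$ as soon as all these complexes vanish.

Lemma~\ref{lem-slices} and Corollary~\ref{cor-conic} below are forms of Zhang's K\"unneth formulas \cite{Zh}. We give direct proofs. The letter $p$ denotes the projection to $X$.

\begin{lem}\label{lem-slices}
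Let $\F\in\SD(X\times Y)$ and $\F_y=\F|_{X\times\{y\}}$. Then $SS(\F)$ misses $\Omega\times T^*Y$ if and only if $SS(\F_y)$ misses $\Omega$ for all $y$.
\end{lem}

\begin{proof}
Assume that $SS(\F)$ misses $\Omega\times T^*Y$. Let $\Sigma$ be a test set and let $W\subset Y$ be open. Choose $\beta_m\in C_c^\infty(W,[0,1])$ increasing to $1$ on $W$. The sets $\{0\leq x_1<\beta_m(y)\kappa(x')\}$ are $(\Omega\times T^*Y)$-lenses and form an increasing open cover of $\Sigma\times W$. Thus $\RHom(k_{\Sigma\times W},\F)=0$, and the singular support of $p_*(\F|_{X\times W})$ misses $\Omega$. Now $\F_y$ is the colimit of these objects over $W\ni y$.

Conversely, assume that all $SS(\F_y)$ miss $\Omega$. For a $(-\Omega)$-lens $\Sigma$, the direct image of $k_{\Sigma\times Y}\otimes\F$ on $Y$ has zero stalks. By the third criterion above, the singular support of $\F^W=p_!(\F\otimes k_{X\times W})$ misses $\Omega$ for every open $W$. Consider the kernels in $\SD(Y\times Y)$ whose composition with $\F$ has singular support disjoint from $\Omega\times T^*Y$. They are stable under colimits and shifts. They include the generators $k_{W\times W'}$, for which the composition is $\F^W\boxtimes k_{W'}$. So they include $k_\Delta$.
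\end{proof}

For $\HH\in\SD(X\times\R)$ and $a<b$ we have
\begin{equation}\label{eq-taut}
p_!(\HH\otimes k_{X\times]a,b]})\simeq\colim_{\delta\downarrow0}\ p_*\rhom(k_{X\times[a+\delta,b+\delta[},\HH).
\end{equation}
Indeed, for $c<a$, the stalk at $x$ of the left side is the cohomology of the compact pair $(\{x\}\times[c,b],\{x\}\times[c,a])$. That of the right side is the colimit over a basis of open neighbourhoods of this pair. We write $(u;\upsilon)$ for the coordinates on $T^*\R$.

\begin{lem}\label{lem-interval}
If $SS(\HH)$ misses $\Omega\times\{\upsilon>0\}$, then the singular support of $p_!(\HH\otimes k_{X\times]a,b]})$ misses $\Omega$.
\end{lem}

\begin{proof}
By \eqref{eq-taut} it suffices to show that $\RHom(k_{\Sigma\times[a,b[},\HH)=0$ for all $a<b$ and all test sets $\Sigma$. Choose smooth non-increasing functions $\beta_m\colon\R\to[0,1]$, equal to $1$ on $]-\infty,-1]$, which increase with $m$ to the indicator function of $]-\infty,0[$. For $c\in[a,b]$ put
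$$
O_m(c)=\{x_1-\beta_m(u-c)\kappa(x')+e^u/m<0\}.
$$
These sets increase with $c$, and the differential of the defining function lies in $\Omega\times\{\upsilon>0\}$. For large $m$, the set $O_m(b)\setminus O_m(a)$ is therefore a lens for this open cone. As $m\to\infty$, the set $O_m(c)$ increases to
$$
O(c)=\{x_1<0\}\cup\{x_1<\kappa(x'),\ u<c\},
$$
and $O(b)\setminus O(a)=\Sigma\times[a,b[$. So $k_{\Sigma\times[a,b[}$ is the colimit of the cones of $k_{O_m(a)}\to k_{O_m(b)}$, on which $\RHom(-,\HH)$ vanishes.
\end{proof}

\begin{cor}\label{cor-conic}
Let $\G\in\T(X)$ with $RS(\G)\cap\Omega=\emptyset$. Then $SS(\G_t)$ misses $\Omega$ for every $t$, and $SS(\G)$ misses $\Omega\times T^*\R$.
\end{cor}

\begin{proof}
Since $\G\simeq\G*k_{[0,+\infty[}$, we have $\G_t\simeq\colim_{a\to-\infty}p_!(\G\otimes k_{X\times]a,t]})$. Apply Lemma~\ref{lem-interval}, then Lemma~\ref{lem-slices}.
\end{proof}

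For $Z\subset T^*X$ closed, let $Z^\flat$ be the closure of the union of the sets $RS(\G)$, $\G\in\T(X)$, that are contained in $Z$.

\begin{lem}\label{lem-core}\leavevmode
\begin{enumerate}
\item $Z^\flat=RS(\G)$ for some $\G\in\T(X)$.
\item If $\F\in\T(X\times Y)$ and $RS(\F)\subset Z\times T^*Y$, then $RS(\F)\subset Z^\flat\times T^*Y$.
\item If $Z$ is conic, then $Z^\flat=SS(\F)$ for some $\F\in\SD(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take the direct sum of countably many objects whose reduced singular supports have dense union in $Z^\flat$. For (2), apply Lemma~\ref{lem-slices} on $X\times\R$ in both directions: the slices satisfy $RS(\F_y)\subset Z$, hence $RS(\F_y)\subset Z^\flat$.

For (3), take $\G$ as in (1) and $\F=\bigoplus_{t\in\R}\G_t$. Corollary~\ref{cor-conic} gives $SS(\F)\subset Z\cup0_X$. Moreover $\G$ vanishes outside $(Z\cap0_X)\times\R$. Thus $SS(\F)\subset Z$, and so $SS(\F)=RS(\F\boxtimes k_{[0,+\infty[})\subset Z^\flat$. Conversely, Lemma~\ref{lem-slices} and the inclusion $\supp\G\subset\supp\F\times\R$ give $SS(\G)\subset SS(\F)\times T^*\R$. Hence $Z^\flat\subset SS(\F)$.
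\end{proof}

We shall also use the microlocal projectors of \cite{Ta,Ku,KSZ}, but only their formal properties. Let $W\subset T^*X$ be open. By the lens criterion, the $\G\in\T(X)$ with $RS(\G)\cap W=\emptyset$ form the right orthogonal of a set of objects. So there is a triangle of exact functors
$$
P_W\F\to\F\to Q_W\F\xrightarrow{+1}
$$
in which $RS(Q_W\F)\cap W=\emptyset$ and $P_W\F$ is left orthogonal to all such $\G$. By uniqueness, it commutes with $T_c$ and $\tau_c$. Consequently, \emph{$\tau_a(\F)$ factors through an object whose reduced singular support misses $W$ if and only if $P_W\F$ is $a$-torsion}. Indeed $P_W$ kills such objects, and if $P_W\F$ is $a$-torsion then $\tau_a(\F)$ factors through $Q_W\F$.

\section{Quantization and the spectral norm}

Let $M$ be a closed connected manifold. We recall the following facts from \cite{GKS}, \cite[\S4]{GV} and \cite[\S5]{AI2}. Each $\varphi\in\DHam_c(T^*M)$ has a kernel $\K_\varphi\in\T(M\times M)$, equal to $\one$ outside a compact set, with $\K_\id=\one$ and $\K_\varphi\circ\K_\psi\simeq\K_{\varphi\psi}$.

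Let $\F\in\T(M\times Y)$ and let $\xi$ be the covector along $M$. Outside $\{\xi=0,\tau=0\}$, the functor $\K_\varphi\circ-$ moves $SS(\F)$ by $\widehat\varphi\times\id$, where the homogeneous lift $\widehat\varphi$ is the identity on $\{\tau=0\}$. In particular
$$
RS(\K_\varphi\circ\F)=(\varphi\times\id)(RS(\F)).
$$
In the same way, composition on the right only affects the second factor.

A morphism of $\T(M\times M)$ will be called an {\bf isomorphism at infinity} if its cone has compact support. These morphisms satisfy the two-out-of-three rule, include the $\tau_c(\K_\varphi)$, and are preserved by composition with $\K_\psi$ on either side. We use the spectral norm of \cite[Definition 5.8]{GV}, that is, $\gamma(\varphi)=c(\varphi)+c(\varphi^{-1})$ with
$$
c(\varphi)=\inf\{c\mid\text{there is an isomorphism at infinity }\one\to T_c\K_\varphi\}.
$$
It is conjugation invariant, satisfies the triangle inequality, and is bounded by Hofer's norm \cite{AI1,AI2}. For the comparison with Floer theory, see \cite[Appendix E]{GV} and the comment on signs in \cite[\S3.2]{As}.

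\begin{lem}\label{lem-factor}
If $\gamma(\varphi)<a$ and $\F\in\T(M\times Y)$, then $\tau_a(\F)$ factors through $T_c\K_\varphi\circ\F$ for some $c$.
\end{lem}

\begin{proof}
There are isomorphisms at infinity $\one\to T_c\K_\varphi$ and $\one\to T_{a-c}\K_{\varphi^{-1}}$. The second gives one from $T_c\K_\varphi$ to $T_a\one$. Since $\Hom(\one,T_a\one)=k$, the composite is a non-zero multiple of $\tau_a(\one)$. Now compose with $\F$.
\end{proof}

\begin{rem}\label{rem-unstable}
Suppose $x\in RS(\F)\cap U\subset V$, and let $B\subset U$ be an open neighbourhood of $x$. Then $P_B\F\neq0$, so it fails to be $a$-torsion for some $a>0$. By Lemma~\ref{lem-factor}, every $\varphi\in\DHam_c(U)$ with $\varphi(V)\cap B=\emptyset$ has $\gamma(\varphi)\geq a$. So $V$ is $\gamma$-rigid in $U$ at $x$.
\end{rem}

Let now $f\in C_c^\infty(T^*M)$ be non-negative. Write $\varphi_f^u$ for its flow, $\varphi_f=\varphi_f^1$ and $\K_f=\K_{\varphi_f}$. The objects $\K_{\varphi_f^u}\circ\F$ are the slices of a family $\HH\in\T(M\times Y\times\R_u)$. On $SS(\HH)$ we have $\upsilon=0$ where $\tau=0$. Where $\tau>0$, we have $\upsilon=-\tau f(x;\xi/\tau)$, and the point lies over $(\varphi_f^u\times\id)(RS(\F))$.

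Since $\upsilon\leq0$, the direct image of $\HH\otimes k_{[0,1]}$ along $u$ is $\F$. Restriction to $u=1$ gives the continuation morphism $\F\to\K_f\circ\F$ of \cite[Proposition 4.8]{GKS}. We let $\C_f$ be the cone of $\one\to\K_f$. Then $\C_f\circ\F$ is the direct image of $\HH\otimes k_{[0,1[}[1]$ along $u$.

\begin{lem}\label{lem-cone}
The kernel $\C_f$ has compact support. For $\F\in\T(M\times Y)$,
\begin{enumerate}
\item $SS(\C_f\circ\F)\subset\big(\rho^{-1}(\supp f)\cup\{\xi=0,\tau=0\}\big)\times T^*Y$;
\item $\C_f\circ\F=0$ if $RS(\F)$ misses $\supp f\times T^*Y$.
\end{enumerate}
\end{lem}

\begin{proof}
The right side of (1) is closed, and $\upsilon=0$ on $SS(\HH)$ over its complement. So (1) follows from Lemma~\ref{lem-interval}, after reversing $u$. In case (2), $\upsilon$ vanishes on all of $SS(\HH)$, so $\HH$ is constant in $u$. For $\F=\one$ the same holds for $u\in[0,1]$ and $|t|$ large, which gives the first claim.
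\end{proof}

\section{The spectral norm of commutators}

We write $[\varphi,\psi]=\varphi\psi\varphi^{-1}\psi^{-1}$. The goal of this section is the following estimate.

\begin{prop}\label{prop-comm}
Let $Z\subset T^*M$ be closed and $B\subset T^*M$ open, with $s(Z,B)<a$. Let $f\in C_c^\infty(B)$ be non-negative. There is a compact set $C\subset T^*M\setminus Z$ such that
$$
\gamma([\varphi_f,\varphi_g])\leq2a
$$
for all non-negative $g\in C_c^\infty(T^*M\setminus C)$.
\end{prop}

\begin{lem}\label{lem-square}
Let $f,g\geq0$. If $\C_f\circ\C_g$ is $a$-torsion, then $\gamma([\varphi_f,\varphi_g])\leq2a$.
\end{lem}

\begin{proof}
Put $\Phi=[\varphi_f,\varphi_g]$. Let $\mathcal R$ be the pushout of the continuation morphisms $\alpha\colon\one\to\K_f$ and $\beta\colon\one\to\K_g$. Composing $\alpha$ and $\beta$ as kernels, in the two orders, gives two commutative squares. They yield morphisms
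$$
\K_f\circ\K_g\longleftarrow\mathcal R\longrightarrow\K_g\circ\K_f
$$
with cones $\C_f\circ\C_g$ and $\C_g\circ\C_f$. Both are isomorphisms at infinity. Since the first cone is $a$-torsion, $\tau_a(\K_f\circ\K_g)$ lifts to $T_a\mathcal R$, and the lift is an isomorphism at infinity. We get an isomorphism at infinity $\K_f\circ\K_g\to T_a\K_g\circ\K_f$. Composing on the right with $\K_g^{-1}\circ\K_f^{-1}$ gives $c(\Phi^{-1})\leq a$.

Next let $\mathcal R'$ be the fibre product of $\K_f^{-1}\circ\alpha\colon\K_f^{-1}\to\one$ and $\beta\circ\K_g^{-1}\colon\K_g^{-1}\to\one$. In the same way we have isomorphisms at infinity
$$
\K_f^{-1}\circ\K_g^{-1}\longrightarrow\mathcal R'\longleftarrow\K_g^{-1}\circ\K_f^{-1}.
$$
The cone of the first is a shift of $\K_f^{-1}\circ\C_f\circ\C_g\circ\K_g^{-1}$, which is $a$-torsion. Lifting $\tau_a(\mathcal R')$, we get an isomorphism at infinity $\K_g^{-1}\circ\K_f^{-1}\to T_a\K_f^{-1}\circ\K_g^{-1}$. Composing on the left with $\K_f\circ\K_g$ gives $c(\Phi)\leq a$.
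\end{proof}

The hypothesis of Proposition~\ref{prop-comm} concerns sheaves supported on $Z$ itself, whereas $g$ is only supported near $Z$. The next lemma bridges this gap.

\begin{lem}\label{lem-compact}
Let $\mathcal Q_0\to\mathcal Q_1\to\cdots$ be a sequence in $\T(M\times M)$ with colimit $\mathcal Q_\infty$. Put $\E_j=\C_f\circ\mathcal Q_j$ for $j\leq\infty$, and let $\varepsilon>0$. If a morphism $\C_f\to\E_0$ becomes zero in $\E_\infty$, then it becomes zero in $T_\varepsilon\E_j$ for large finite $j$.
\end{lem}

\begin{proof}
Put $h(\G,\E)=\colim_{\delta\downarrow0}\RHom(\G,T_{-\delta}\E)$. The map from $\Hom(\G,\E)$ to $\Hom(\G,T_\varepsilon\E)$ factors naturally through $H^0h(\G,T_\varepsilon\E)$. Replacing $\mathcal Q_j$ by $T_\varepsilon\mathcal Q_j$, we see that it suffices to prove that
\begin{equation}\label{eq-compact}
\colim_j h(\G,\E_j)\to h(\G,\E_\infty)
\end{equation}
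is an isomorphism for $\G=\C_f$.

First take $\G=\one_b=k_{\Delta\times[0,b[}$. Let $i$ be the inclusion of $\Delta\times\R$ in $M\times M\times\R$. By \eqref{eq-taut},
$$
h(\one_b,\E)\simeq\rsect_c(\Delta\times\,]0,b];i^!\E).
$$
By Lemma~\ref{lem-cone}, we have $\xi=0$ on $SS(\E_j)\cap\{\tau=0\}$ for all $j\leq\infty$. So $i$ is non-characteristic for $\E_j$, and $i^!\E_j$ is naturally isomorphic to $i^{-1}\E_j$ tensored with the relative dualizing complex \cite[Proposition 5.4.13]{KS}. Since $i^{-1}$ and $\rsect_c$ commute with colimits, \eqref{eq-compact} is an isomorphism for $\one_b$.

The objects $\K_f^{-1}\circ\E_j$ satisfy the same condition on $\{\tau=0\}$. Hence \eqref{eq-compact} is an isomorphism for $\K_f\circ\one_b$, and then for the cone $\C_f\circ\one_b$. This cone is the fibre of $\tau_b(\C_f)$. As $\C_f$ has compact support, $\tau_b(\C_f)=0$ for large $b$. Then $\C_f$ is a direct summand of $\C_f\circ\one_b$, and we are done.
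\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-comm}]
Exhaust $T^*M\setminus Z$ by an increasing sequence of open sets $W_j$ with compact closures in $T^*M\setminus Z$. The projectors of $W_j\times T^*M$, applied to $\one$, give triangles
$$
\mathcal P_j\to\one\xrightarrow{\eta_j}\mathcal Q_j\xrightarrow{+1}
$$
and morphisms $\mathcal Q_j\to\mathcal Q_{j+1}$ compatible with the $\eta_j$. The colimit satisfies $RS(\mathcal Q_\infty)\subset Z\times T^*M$.

Choose $a'$ with $s(Z,B)<a'<a$. Then $\tau_{a'}(\mathcal Q_\infty)$ factors through an object whose reduced singular support misses $B\times T^*M$. By Lemma~\ref{lem-cone}(2), $\C_f\circ\mathcal Q_\infty$ is $a'$-torsion. We apply Lemma~\ref{lem-compact} to the sequence $T_{a'}\mathcal Q_j$, with $\varepsilon=a-a'$. It gives a finite $j$ such that the composite
\begin{equation}\label{eq-zero}
\C_f\xrightarrow{\tau_a}T_a\C_f\xrightarrow{\eta_j}T_a\C_f\circ\mathcal Q_j
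\end{equation}
is zero. We take $C=\overline{W_j}$.

Let $g\geq0$ be supported outside $C$. By Lemma~\ref{lem-cone}(1), $RS(\C_g)$ misses $W_j\times T^*M$. Right composition with $\K_g$ is an equivalence preserving the class of objects with this property, so it also preserves the left orthogonal of this class. Therefore $\mathcal P_j\circ\C_g$, which is the cone of $\mathcal P_j\to\mathcal P_j\circ\K_g$, lies in the left orthogonal. So the morphism $\mathcal P_j\circ\C_g\to\C_g$ is zero, and $\C_g\to\mathcal Q_j\circ\C_g$ has a left inverse.

Now compose \eqref{eq-zero} on the right with $\C_g$. The second arrow acquires a left inverse, so $\tau_a(\C_f\circ\C_g)=0$. We conclude by Lemma~\ref{lem-square}.
\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-energy}}

\subsection{The upper bound}

The purpose of the extra factor $T^*S^1$ is that, in the product, the required displacement can be done by a commutator.

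\begin{lem}\label{lem-geom}
Let $X$ be a manifold. In $T^*X$, let $Z$ be closed, $B$ open and $A\subset B$ compact. Let $D$ be a rectangle. There are a relatively compact open set $O\subset T^*S^1$ and a non-negative $f\in C_c^\infty(B\times O)$ with the following property. For every compact $C\subset(T^*X\setminus Z)\times T^*S^1$, there is a non-negative $g\in C_c^\infty((T^*X\times O)\setminus C)$ such that $\Phi=[\varphi_f,\varphi_g]$ satisfies
$$
\Phi\in\DHam_c\big((B\cup(T^*X\setminus Z))\times O\big),\qquad\Phi(Z\times0_{S^1})\cap(A\times D)=\emptyset.
$$
The set $O$ depends only on $D$, and shrinks to a point when $D$ does.
\end{lem}

\begin{proof}
Choose $h\geq0$, supported in a rectangle $D'$, such that $\varphi_h^{-1}(D)$ misses $0_{S^1}$. For this, cut off a positive affine function of the arc coordinate, whose flow is a vertical translation. In the same way, choose $h'\geq0$, supported in a relatively compact open set $O\supset D'$, such that $\varphi_{h'}(D')$ misses $0_{S^1}$. Both $D'$ and $O$ can be taken small when $D$ is small.

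Let $f=\chi h$, where $\chi\in C_c^\infty(B,[0,1])$ equals $1$ near $A$. Given $C$, choose $\chi'\in C_c^\infty(T^*X\setminus Z,[0,1])$ equal to $1$ near the projection of $C$. Choose $\beta\in C_c^\infty(T^*X,[0,1])$ equal to $1$ near $L=\supp\chi\cup\supp\chi'$. Put
$$
g=(\beta-\chi')h',\qquad\bar g=(1-\chi')h'.
$$
Then $g\geq0$, and $g$ vanishes near $C$. The flow of $\bar g$ is complete, preserves $L\times O$, and agrees there with the flow of $g$. Since $\supp f\subset L\times O$, we have
$$
\Theta:=\varphi_g\varphi_f^{-1}\varphi_g^{-1}=\varphi_{\bar g}\varphi_f^{-1}\varphi_{\bar g}^{-1},
$$
and $\Theta$ is generated by a Hamiltonian supported in $L\times O$. This gives the claim on the support of $\Phi=\varphi_f\Theta$.

For $z\in Z$ and $\zeta\in0_{S^1}$, we have $\varphi_{\bar g}^{-1}(z,\zeta)=(z,\varphi_{h'}^{-1}(\zeta))$. This point is outside $\supp f$, because $\varphi_{h'}^{-1}(\zeta)\notin D'$. So $\Theta$ fixes $Z\times0_{S^1}$ pointwise, and $\Phi(Z\times0_{S^1})=\varphi_f(Z\times0_{S^1})$. Finally, $\varphi_f^{-1}(A\times D)=A\times\varphi_h^{-1}(D)$ misses $T^*X\times0_{S^1}$.
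\end{proof}

\begin{prop}\label{prop-upper}
For every rectangle $D$, we have $e_U(V,A;D)\leq2s_U(V,A)$.
\end{prop}

\begin{proof}
Let $Z=V\cup(T^*N\setminus U)$ and $a>s_U(V,A)$. Choose an open set $B$ with $A\subset B\subset U$ and $s(Z,B)<a$. Counting $S^1$ among the parameters $Y$, we get $s(Z\times T^*S^1,B\times T^*S^1)<a$. Take $f$ from Lemma~\ref{lem-geom}, then $C$ from Proposition~\ref{prop-comm} with $M=N\times S^1$, and then $g$ from Lemma~\ref{lem-geom}. The commutator $\Phi$ lies in $\DHam_c(U\times O)$, moves $V\times0_{S^1}$ off $A\times D$, and has $\gamma(\Phi)\leq2a$.
\end{proof}

\subsection{The lower bound}

\begin{lem}\label{lem-long}
Let $\E\in\T(X)$ and $0<a<b$. If $\E*k_{[0,b[}$ is $a$-torsion, so is $\E$.
\end{lem}

\begin{proof}
The morphism $\tau_a(\E)$ vanishes on the fibre of $\tau_b(\E)$. So $\tau_a=w\,\tau_b$ for some $w\colon T_b\E\to T_a\E$. The endomorphism $v=T_{-a}(w)\,\tau_{b-a}$ of $\E$ then satisfies $\tau_a v=\tau_a$. Hence $\tau_a(\E)$ factors through the colimit of $\E\xrightarrow{v}\E\xrightarrow{v}\cdots$. But $v^m$ factors through $\tau_{m(b-a)}(\E)$, so this colimit has zero stalks by \eqref{eq-colim}.
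\end{proof}

\begin{prop}\label{prop-lower}
For $D=I\times[-r,r]$ we have
$$
e_U(V,A;D)\geq\min\{s_U(V,A),\ r|I|/2\}.
$$
\end{prop}

\begin{proof}
Let $\Phi$ be as in the definition of $e_U(V,A;D)$, and assume $\gamma(\Phi)<a<b<r|I|/2$. We show that $s_U(V,A)\leq a$. Put $Z=V\cup(T^*N\setminus U)$. The closed set $\Phi(Z\times0_{S^1})$ misses $A\times D$, hence it misses $B\times D$ for some open $B\supset A$.

Choose a smooth $\ell\colon S^1\to[0,b]$, supported in $I$, such that $|\ell'|\leq r$ and $\{\ell>t\}$ is a non-empty interval for $0\leq t<b$. Let $\mathcal S=k_{\{0\leq t<\ell(\theta)\}}$ and let $q$ be the projection forgetting $\theta\in S^1$. Then $q_!\mathcal S\simeq k_{[0,b[}[-1]$. The functor
$$
\Pi\colon\T(N\times S^1\times Y)\to\T(N\times Y),\qquad\Pi(\G)=q_!(\G*\mathcal S)[1],
$$
commutes with $T_c$ and $\tau_c$, and $\Pi(q^{-1}\F)\simeq\F*k_{[0,b[}$.

Now let $RS(\F)\subset Z\times T^*Y$ and put $\G=\K_\Phi\circ q^{-1}\F$. Then $RS(\G)$ misses $B\times D\times T^*Y$. The object $\G*\mathcal S$ is supported over $I$. It is the fibre of a morphism from $\G$ to the image of $\G$ under $t\mapsto t+\ell(\theta)$. Since $|\ell'|\leq r$, its reduced singular support misses $B\times0_{S^1}\times T^*Y$. By the estimate for proper direct images, $RS(\Pi(\G))$ misses $B\times T^*Y$.

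By Lemma~\ref{lem-factor}, $\tau_a(\F*k_{[0,b[})$ factors through a translate of $\Pi(\G)$. So $(P_{B\times T^*Y}\F)*k_{[0,b[}$ is $a$-torsion. By Lemma~\ref{lem-long}, so is $P_{B\times T^*Y}\F$. Thus $s(Z,B)\leq a$.
\end{proof}

Theorem~\ref{thm-energy} follows from Propositions~\ref{prop-upper} and~\ref{prop-lower}, letting $r\to+\infty$.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $Z=V\cup(T^*N\setminus U)$. By definition, $V$ is stably $\gamma$-rigid in $U$ at $x$ if and only if $e_U(V,A;D)>0$ whenever $A\times D$ is a neighbourhood of $(x,o)$. We claim that this happens exactly when $x\in Z^\flat$.

Write $Z^\flat=RS(\G)$. If $x\in Z^\flat$ and $W$ is the interior of $A$, then $P_W\G\neq0$. So $s_U(V,A)>0$, and $e_U(V,A;D)>0$ by Proposition~\ref{prop-lower}. If $x\notin Z^\flat$, take $A$ disjoint from $Z^\flat$. Then $s_U(V,A)=0$ by Lemma~\ref{lem-core}(2), and $e_U(V,A;D)=0$ by Proposition~\ref{prop-upper}.

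This proves the claim. The three statements now follow from parts (1) and (3) of Lemma~\ref{lem-core}.
\end{proof}

\subsection{The local statement}

\begin{proof}[Proof of Proposition~\ref{prop-local}]
Condition (1) implies (2) by Theorem~\ref{thm-main}, and it implies (3) by Remark~\ref{rem-unstable}. Suppose that (1) fails, and let $U$ be any open neighbourhood of $x$. As above, $s_U(V\cap U,A)=0$ for some compact neighbourhood $A$ of $x$. The proof of Proposition~\ref{prop-upper} gives maps in $\DHam_c(U\times O)$, with arbitrarily small $\gamma$, that move $V\times0_{S^1}$ off $A\times D$. Since $U$ and $O$ can be taken arbitrarily small, (2) fails.

It remains to prove that (3) implies (1) when $V$ lies in a hypersurface near $x$. Both conditions are invariant under $\DHam_c(T^*N)$. So we may work in a chart $\R^{n-1}\times\R$ of $N$, with coordinates $(z,\theta,\sigma)\in T^*\R^{n-1}\times T^*\R$, and assume that the hypersurface is $\{\sigma=0\}$ and that $x=(z_0,0,0)$. Choose $U=U_0\times J\times J$, with $J$ a small open interval around $0$, such that $V\cap U\subset\{\sigma=0\}$ and $V\cap U$ is $\gamma$-rigid in $U$ at $x$. Replace $V$ by $V\cap U$. Let $R\subset V$ be the set of points at which $V$ is $\gamma$-rigid in $U$. It is closed in $U$, and it is the analogue of Usher's rigid locus \cite{U1}.

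\smallskip\noindent(i) \emph{The set $R$ is $\gamma$-rigid in $U$.} Let $\Gamma_V$ be the $\gamma$-closure of $\DHam_c(U\setminus V)$ in $\DHam_c(U)$. It is a subgroup. We claim that $V$ fails to be $\gamma$-rigid at $y$ if and only if $\DHam_c(B)\subset\Gamma_V$ for some open $B\ni y$.

Indeed, suppose $\gamma(\varphi_j)\to0$ and $\varphi_j(V)\cap B=\emptyset$. Then each $\psi\in\DHam_c(B)$ is the limit of $\varphi_j^{-1}\psi\varphi_j\in\DHam_c(U\setminus V)$. Conversely, as $V$ has empty interior, there is $\psi\in\DHam_c(B)$ with $y\notin\psi(V)$. If $\psi_j\in\DHam_c(U\setminus V)$ converges to $\psi$, then $\psi\psi_j^{-1}$ converges to $\id$ and sends $V$ to the fixed set $\psi(V)$.

By the claim and the fragmentation lemma \cite{Ba}, $\DHam_c(U\setminus R)\subset\Gamma_V$. So $\Gamma_R=\Gamma_V$, and the claim applied to $R$ proves (i).

\smallskip\noindent(ii) \emph{We have $R=R_0\times J\times\{0\}$ for some $R_0$ closed in $U_0$.} Consider Hamiltonians $\chi(z,\theta)\kappa_j(\sigma)$ supported in $U$, where $\kappa_j(\sigma)=\sigma$ near $0$ and $\sup|\kappa_j|\to0$. Their time one maps tend to $\id$ for $\gamma$. They all induce the same diffeomorphism of $\{\sigma=0\}$, generated by $\pm\chi\partial_\theta$. Given $z$, $\theta_1$ and $\theta_2$, we can choose $\chi$ so that this diffeomorphism sends $(z,\theta_1,0)$ to $(z,\theta_2,0)$. If the first point is not in $R$, then $R$ is not $\gamma$-rigid at the second. By (i), the second point is not in $R$.

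\smallskip\noindent(iii) Put $Z_0=R_0\cup(T^*\R^{n-1}\setminus U_0)$, and suppose $z_0\notin Z_0^\flat$. Let $B=U_0\setminus Z_0^\flat$, and let $Z$ be the union of $Z_0\times T^*\R$ and $T^*N\setminus T^*\R^n$. Lemma~\ref{lem-core}(2), applied in the chart, gives $s(Z,B\times T^*\R)=0$.

View $J$ as an arc of $S^1$. Apply Lemma~\ref{lem-geom} to $Z_0$, a compact neighbourhood $A\subset B$ of $z_0$, and a rectangle $D$ around the origin so small that $O\subset J\times J$. With Proposition~\ref{prop-comm} for $M=N$, we obtain maps in $\DHam_c(U)$, with arbitrarily small $\gamma$, that move $R$ off $A\times D$. This contradicts (i).

Hence $z_0\in Z_0^\flat=RS(\G)$ for some $\G\in\T(\R^{n-1})$. The extension by zero of $\G\boxtimes k_\R$ satisfies (1).
\end{proof}

\section{A $\gamma$-rigid set that is not a singular support}

We prove Theorem~\ref{thm-example}. We first identify the Tamarkin category of $\CC P^2$ minus a point with a category of twisted sheaves on $S^2\times\CC$. No non-zero twisted sheaf is locally constant along $S^2$; this is the Stiefel--Whitney obstruction to quantization of \cite{Gu}. The corresponding coisotropic set is nevertheless detected by a functor, namely the intertwining functor of Beilinson and Bernstein \cite{BB}.

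\subsection{Twisted sheaves}

Cover $S^2=\CC\cup\{\infty\}$ by the discs $O_+=\{|w|<2\}$ and $O_-=\{|w|>1\}$, and put $O_0=O_+\cap O_-$. Let $\mathcal L$ be the rank one local system on $\CC^*$ with monodromy $-1$. A {\bf twisted sheaf} on $S^2\times X$ is a pair of sheaves $\G_\pm$ on $O_\pm\times X$, with an isomorphism $\G_-\simeq\G_+\otimes\mathcal L$ over $O_0$. Singular supports and the Tamarkin category make sense for twisted sheaves, since they are local on $S^2$.

Give $\CC$ the real scalar product $\langle x,z\rangle=\operatorname{Re}(x\bar z)$, and let $S_w(y)=w\bar y$. For $w\neq0$, this map is symmetric with eigenvalues $\pm|w|$, and both eigenline bundles over $O_0$ are M\"obius bundles. Its inverse $S_w^{-1}=S_{1/\bar w}$ extends smoothly to $w=\infty$. Let $E$ be obtained by gluing $O_+\times\CC_x$ to $O_-\times\CC_y$ by $x=-S_wy$. This plane bundle has Euler number $\pm1$, so we may identify $E$ with $\CC P^2\setminus\{m_0\}$ for a point $m_0$.

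We write $e^\phi\F$ for the inverse image of $\F$ under $t\mapsto t+\phi$, and $\int_x$ for the proper direct image along $x$. Tamarkin's Fourier transform $\F\mapsto\int_xe^{\langle x,z\rangle}\F$ is an equivalence of Tamarkin categories, with arbitrary parameters \cite[Theorem 3.5]{Ta}.

It moves $SS\cap\{\tau>0\}$ by the homogeneous symplectic map generated by its phase. Indeed, by the estimate for non-proper direct images (\cite{Ta}, \cite[\S1]{GS}), a point in the singular support of the transform is a limit of points of $SS(e^{\langle x,z\rangle}\F)$, with $x$ forgotten, whose covectors along $x$ tend to $0$. Their covectors along $z$ are $\tau x$, so $x$ converges when the limit has $\tau>0$. This gives one inclusion, and the inverse transform gives the other.

Choose $\beta\in C^\infty(O_-)$ equal to $1$ on $O_0$ and to $0$ near $\infty$. For $\F\in\T(E\times Y)$, define objects of $\T(O_\pm\times\CC_z\times Y)$ by
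\begin{align*}
\mathcal A_+\F&=\int_xe^{\phi_+}\F,&\phi_+&=\langle x,z\rangle+\tfrac12\langle S_wz,z\rangle,\\
\mathcal A_-\F&=\int_\eta\int_ye^{\phi_-}\F\,[1],&\phi_-&=-\tfrac\beta2\langle S_wy,y\rangle+\langle y-z,\eta\rangle-\tfrac12\langle S_w^{-1}\eta,\eta\rangle.
\end{align*}
Both are composites of Fourier transforms and changes of variables. So they are equivalences over $O_\pm$, compatible with restriction to open subsets of $O_\pm$. Over $O_0$, putting $\eta'=\eta-S_w(y-z)$, we find
$$
\phi_-=\phi_+-\tfrac12\langle S_w^{-1}\eta',\eta'\rangle.
$$
The proper direct image of $k_{\{t+u^2-v^2\geq0\}}$ along $(u,v)\in\R^2$ is $k_{[0,+\infty[}[-1]$, tensored with the orientation line of the $u$-axis. Therefore $\mathcal A_-\F\simeq\mathcal A_+\F\otimes\mathcal L$ over $O_0$, naturally in $\F$.

By gluing, $\mathcal A=(\mathcal A_+,\mathcal A_-)$ is an equivalence from $\T(E\times Y)$ to the twisted Tamarkin category of $S^2\times\CC\times Y$. The two phases generate the same transformation over $O_0$. So $\mathcal A$ moves $SS\cap\{\tau>0\}$ by $\widehat\chi\times\id_{T^*Y}$, where $\widehat\chi$ lifts a symplectomorphism $\chi\colon T^*E\to T^*(S^2\times\CC)$. We put
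$$
V=\chi^{-1}(0_{S^2}\times T^*\CC),\qquad Z=V\cup T^*_{m_0}\CC P^2.
$$
The set $Z$ is closed in $T^*\CC P^2$.

\begin{lem}\label{lem-nosheaf}
If $\F\in\T(\CC P^2)$ and $RS(\F)\subset Z$, then $\F$ vanishes over $E$.
\end{lem}

\begin{proof}
By Corollary~\ref{cor-conic}, the covector along $O_\pm$ vanishes on $SS(\mathcal A_\pm\F)$. As $O_\pm$ is a disc, $\mathcal A_\pm\F\simeq k_{O_\pm}\boxtimes\G_\pm$ for some $\G_\pm$. Integrating the gluing isomorphism over $O_0$, we get
$$
\rsect_c(O_0;k)\otimes\G_-\simeq\rsect_c(O_0;\mathcal L)\otimes\G_+.
$$
The right side is zero because $-1\neq1$ in $k$. So $\G_-=0$, and then $\G_+=0$.
\end{proof}

\begin{lem}\label{lem-intertwine}
There is an exact endofunctor $\mathcal I$ of $\T(\CC P^2\times Y)$, commuting with inverse images, tensor products and proper direct images in the variable $Y$, such that
\begin{equation}\label{eq-I}
SS(\mathcal I\F)\cap\{\tau>0\}\subset SS(\F)\cup(\rho^{-1}(Z)\times T^*Y).
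\end{equation}
For each $\mu\in\rho^{-1}(V)$, there is $\F_0\in\T(\CC P^2)$ with $\mu\in SS(\mathcal I\F_0)$ and $\rho(\mu)\notin RS(\F_0)$.
\end{lem}

\begin{proof}
Put $v_+(w)=(w,1)$ and $v_-(w)=(1,1/w)$. On each of the four sets $(O_\pm\times O_\pm)\setminus\Delta$, take the inverse image of $\mathcal L$ under $\det(v_\pm(w),v_\pm(w'))$, and extend it by zero across $\Delta$. Since $v_+=wv_-$ and $\mathcal L$ is multiplicative with trivial square, these four sheaves form a sheaf $\mathcal J$ on $S^2\times S^2$ which is twisted in both variables. Its singular support lies in the union of the zero section and the conormal bundle of $\Delta$.

Let $\G$ be a twisted sheaf on $S^2\times\CC\times Y\times\R$. The two twists in $w'$ cancel in $\mathcal J(w,w')\otimes\G(w')$, so $\mathcal I_0\G=\int_{w'}\mathcal J\otimes\G$ is a twisted sheaf. The tensor product is non-characteristic and the direct image is proper. Hence
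$$
SS(\mathcal I_0\G)\subset SS(\G)\cup\big(0_{S^2}\times T^*(\CC\times Y\times\R)\big).
$$
The functor $\mathcal I_0$ commutes with convolution in $t$, so it preserves the twisted Tamarkin category. We let $\mathcal I\F$ be the extension by zero of $\mathcal A^{-1}\mathcal I_0\mathcal A(\F|_E)$. This gives \eqref{eq-I}. The commutation properties hold because none of the kernels involves $Y$.

For the last claim, let $\widehat\chi(\mu)$ lie over $w\in S^2$, and take $w_0\in O_+\setminus\{w\}$. Let $\G=k_{\{w_0\}}\boxtimes k_{\{t+\ell(z)\geq0\}}$ with $\ell$ affine. Near $w$, the sheaf $\G$ vanishes, while $\mathcal I_0\G$ is isomorphic to $k\boxtimes k_{\{t+\ell(z)\geq0\}}$. For a suitable $\ell$, we have $\widehat\chi(\mu)\in SS(\mathcal I_0\G)$. Take for $\F_0$ the extension by zero of $\mathcal A^{-1}\G$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-example}}

Let $\pi\colon\CC P^2\times\R_t\to N=\CC P^2\times\R/\mathbb Z$ be the covering map. We use the same letter for the maps it induces. Define closed conic subsets of $T^*N$ by
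$$
\Lambda_0=\{\tau\leq0\}\cup(T^*_{m_0}\CC P^2\times T^*S^1),\qquad\Lambda=\Lambda_0\cup\pi(\rho^{-1}(V)).
$$

If $\F\in\SD(N)$ and $SS(\F)\subset\Lambda$, then $RS(\pi^{-1}\F*k_{[0,+\infty[})\subset Z$. Lemma~\ref{lem-nosheaf} gives $SS(\F)\subset\Lambda_0$. So $\Lambda$ is not a singular support.

The set $\Lambda_0$ is the union of the singular supports of the sheaves $k_{\{m\}\times]a,b]}$ and of the skyscraper sheaves on $\{m_0\}\times S^1$. By Remark~\ref{rem-unstable}, $\Lambda$ is $\gamma$-rigid in $T^*N$ at the points of $\Lambda_0$. It remains to treat $x=\pi(\mu)$ with $\mu\in\rho^{-1}(V)$.

Write $t'$ for the extra variable of $\T(N)$. We apply Lemma~\ref{lem-intertwine} with $Y=\R_{t'}$ and put
$$
\mathcal I'\F=\pi_!\,\mathcal I(\pi^{-1}\F*k_{[0,+\infty[}),
$$
the convolution being in $t$. This functor commutes with convolution in $t'$. So it acts on $\T(N)$ and commutes with the $T_c$ and $\tau_c$ of that category. Locally $\pi_!$ is a direct sum of translates, so \eqref{eq-I} gives
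\begin{equation}\label{eq-Iprime}
RS(\mathcal I'\F)\subset RS(\F)\cup\Lambda\qquad\text{for all }\F\in\T(N).
\end{equation}

Take $\F=\pi_!\F_0\boxtimes k_{[0,+\infty[}$, with $\F_0$ as in Lemma~\ref{lem-intertwine}. Then $x\notin RS(\F)$. On the other hand, $\pi_!\mathcal I\F_0\boxtimes k_{[0,+\infty[}$ is a direct summand of $\mathcal I'\F$, so $x\in RS(\mathcal I'\F)$. Let $B$ be any open neighbourhood of $x$ disjoint from $RS(\F)$. Choose $a>0$ such that $P_B\mathcal I'\F$ is not $2a$-torsion.

Suppose that $\varphi\in\DHam_c(T^*N)$ satisfies $\varphi(\Lambda)\cap B=\emptyset$ and $\gamma(\varphi)<a$. Put
$$
\G=\K_\varphi\circ\mathcal I'(\K_{\varphi^{-1}}\circ\F).
$$
By \eqref{eq-Iprime}, $RS(\G)\subset RS(\F)\cup\varphi(\Lambda)$, which misses $B$. By Lemma~\ref{lem-factor}, applied twice, $\tau_{2a}(\mathcal I'\F)$ factors through a translate of $\G$. This contradicts the choice of $a$. So $\Lambda$ is $\gamma$-rigid in $T^*N$ at $x$.\qed

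\section{Questions and comments}

The sheaves given by Theorem~\ref{thm-main} are obtained as colimits, and we do not claim that they are bounded or constructible. The following points remain open.

\begin{Question}
Can the factor $2$ in Theorem~\ref{thm-energy} be lowered? When $V=U$, the two energies are equal. Indeed, in the proof of Proposition~\ref{prop-upper} we then have $Z=T^*N$, so $\C_f=\C_f\circ\one$ is itself $a$-torsion. This gives $\gamma(\varphi_f)\leq a$, and $\varphi_f$ already moves $V\times0_{S^1}$ off $A\times D$.
\end{Question}

\begin{Question}
Does (3) imply (1) in Proposition~\ref{prop-local} for every closed set? The example of Theorem~\ref{thm-example} does not decide this. It rests on a sphere on which $w_2(N)$ is non-zero, so it does not fit in a small ball.
\end{Question}

\begin{Question}
Is there an example as in Theorem~\ref{thm-example} when $k$ has characteristic $2$, or when $N$ is spin?
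\end{Question}

\end{document}
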